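\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\cO{\mathcal O}\def\cL{\mathcal L}\def\cP{\mathcal P}\def\cW{\mathcal W}
\def\fR{\mathfrak R}\def\fZ{\mathfrak Z}\def\fE{\mathfrak E}\def\fc{\mathfrak c}
\def\sC{\mathscr C}\def\hG{\widehat G}
\def\Fr{\mathrm{Fr}}\def\tr{\operatorname{tr}}\def\res{\operatorname{res}}
\def\Ad{\operatorname{Ad}}\def\Hom{\operatorname{Hom}}\def\Sym{\operatorname{Sym}}
\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}

\title{Local Langlands in families:\\ The non-banal primes}
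\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Langlands in families conjecture of Dat, Helm, Kurinczuk and Moss for symplectic, unitary and special orthogonal groups over any $p$-adic field. The result holds over $\ZZ[\sqrt q^{-1}]$, with no other prime inverted. For a general quasi-split group we deduce the conjecture from two expected properties of the local Langlands correspondence: agreement with the Fargues--Scholze parametrization, and the Hiraga--Ichino--Ikeda formula for generic representations. The main step, valid for every reductive group, is an integrality criterion for functions on the stack of Langlands parameters.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Local Langlands in families}
Let $F$ be a $p$-adic field with residue field of order $q$, let $G$ be a connected reductive group over $F$, and put $A=\ZZ[\sqrt q^{-1}]$. Dat, Helm, Kurinczuk and Moss \cite{DHKM3} compare three $A$-algebras:
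\begin{itemize}
\item the ring $\fR_{G,A}$ of global functions on the stack of Langlands parameters;
\item the centre $\fZ_{G,A}$ of the category of smooth $A[G]$-modules;
\item for quasi-split $G$, their model $\fE_{G,A}$ of the endomorphism ring of a Gelfand--Graev representation.
\end{itemize}
The centre contains the subring $\fZ^{\mathrm{ad}}_{G,A}$ of invariants of the adjoint group, which maps to $\fE_{G,A}$, and the subring $\fZ^{\mathrm{St}}_{G,A}$ of elements whose values depend only on the semisimple parameter.

\begin{conjecture}[{\cite[Conjecture 1.1]{DHKM3}}]\label{conj}\leavevmode
\begin{enumerate}
\item[(a)] The semisimple local Langlands correspondence is interpolated by a unique morphism $\fR_{G,A}\to\fZ_{G,A}$, and this morphism takes values in $\fZ^{\mathrm{ad}}_{G,A}$.
\item[(b)] If $G$ is quasi-split, the resulting map $\fR_{G,A}\to\fE_{G,A}$ is an isomorphism.
\end{enumerate}
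\end{conjecture}

For $\GL_n$ this follows from the theorem of Helm and Moss \cite{HM}. The main theorem of \cite{DHKM3} proves it over $A[1/M_G]$ for any \emph{semisimple correspondence} in the axiomatic sense of \cite[Definition 6.19]{DHKM3}, and in particular for symplectic, unitary and odd special orthogonal groups. The integer $M_G$ is divisible by every non-banal prime.

\subsection{The main theorem}
We show that nothing needs to be inverted.

\begin{theorem}\label{main}
Let $G$ be a symplectic, unitary or special orthogonal group over $F$, not necessarily quasi-split. Then Conjecture \ref{conj} holds for $G$. If $G$ is quasi-split, then
\[\fR_{G,A}\simeq\fZ^{\mathrm{St}}_{G,A}\simeq\fE_{G,A}.\]
\end{theorem}

There is no condition on $p$. Even special orthogonal groups, which are not treated in \cite{DHKM3}, are included; for them we use the refinement of Arthur's correspondence in \cite[\S1.3]{DvHKZ}. As in \cite{DHKM3}, the correspondence for classical groups of Arthur, Mok and others is an input; see \cite[\S1.3]{DvHKZ} for its status.

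\subsection{General reductive groups}
The isomorphism is proved by an argument which applies to all groups.

\begin{theorem}\label{general}
Let $\sC$ be a semisimple correspondence for a connected reductive group $G$.
\begin{enumerate}
\item If $\sC$ is the Fargues--Scholze correspondence, then Conjecture \ref{conj}(a) holds for $\sC$.
\item Suppose that $G$ is quasi-split, that Conjecture \ref{conj}(a) holds for $\sC$, and that $\sC$ satisfies the Hiraga--Ichino--Ikeda formula for generic representations (Definition \ref{defP}). Then $\fR_{G,A}\simeq\fZ^{\mathrm{St}}_{G,A}\simeq\fE_{G,A}$.
\end{enumerate}
\end{theorem}

Part (1) is a short deduction from \cite{FS,Sch}, and the substance is in part (2). We do not verify its hypotheses beyond the classical groups, so for general $G$ the conjecture remains conditional on them.

\subsection{Proof of the main theorem}
Fix $\ell\ne p$, let $\Lambda=\overline\ZZ_\ell$, and let $R$ be the factor of $\fR_{G,\Lambda}$ given by a bound on wild ramification. In Section \ref{secform} we define an explicit linear form $\tau$ on $R[1/\ell]$.

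\begin{theorem}\label{criterion}
Let $G$ be any connected reductive group. If $f\in R[1/\ell]$ and $\tau(fR)\subseteq\Lambda$, then $f\in R$.
\end{theorem}

We prove this by constructing dual bases for $\tau$ inside $R$. They interpolate the Hall--Littlewood functions of the centralizers of inertial parameters.

Under Conjecture \ref{conj}(a), the corresponding factor $E$ of $\fE_{G,\Lambda}$ lies between $R$ and $R[1/\ell]$. As the Gelfand--Graev representation is projective, $E$ carries a $\Lambda$-valued trace. The Plancherel formula identifies this trace with $\tau$ up to a unit, and Theorem \ref{criterion} then forces $E=R$.

For unitary and orthogonal groups, part (a) of the conjecture comes from the comparison theorem of Daniels, van Hoften, Kim and Zhang \cite{DvHKZ}. That theorem does not cover $\Sp_{2n}$, and we transfer integrality from $\SO_{4n}$ through the Weil representation. The prime $\ell=2$ then needs the explicit generators found in Appendix \ref{app}.

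\subsection{Connections}
The closest result at non-banal primes that we know of is due to Girsch and Kurinczuk \cite{GK}. For quasi-split classical $G$ they construct an integral transfer morphism from the Gelfand--Graev endomorphism ring of $\GL_N$ to that of $G$. For tame groups and large $p$, Dat and Fintzen \cite{DF} reduce local Langlands in families to depth zero. Neither result is used here.

Several ideas are borrowed. Symmetrizing forms were used to identify Gelfand--Graev endomorphism rings of finite groups by Bonnaf\'e--Kessar \cite{BK} and Li--Shotton \cite{LS}. Lemma \ref{HL} is a twisted form of the classical orthogonality of Hall--Littlewood polynomials \cite{Mac}. The proof of Lemma \ref{nilp} follows the method of Kazhdan and Okounkov \cite{KO}. Producing functions on parameters as Frobenius traces is in the spirit of Zhu's work \cite{Zhu}, and the indexing of our bases was suggested by semiorthogonal decompositions of quotient stacks, as in \cite{BPT}.

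\section{Notation}\label{secnot}

We write $G$ both for the group and for its $F$-points. From now on $\Lambda$ is a subring of $\CC$ obtained from $\overline\ZZ_\ell$, for some $\ell\neq p$, by an isomorphism $\overline\QQ_\ell\simeq\CC$. Thus $\Lambda[1/\ell]=\CC$. Our $\Lambda$-schemes all descend to discrete valuation rings, so Noetherian results apply to them. Elements of a group act on its Lie algebra by $\Ad$, which we often omit.

Let $W_F^0$ be the discretized Weil group of \cite{DHKM1}. Its quotient by the wild inertia group $P_F$ is
\[W=\langle\Fr,s\mid\Fr\,s\,\Fr^{-1}=s^q\rangle.\]
Let $(P_F^e)$ be an exhaustive filtration of $P_F$ by small open subgroups normal in $W_F$. For a $\ZZ[1/p]$-algebra $k$ put
\[\fR^e_{G,k}=\cO\big(Z^1(W_F^0/P_F^e,\hG)_k\big)^{\hG},\qquad\fR_{G,k}=\varprojlim_e\fR^e_{G,k}.\]
Each $\fR^e_{G,k}$ is a direct factor of $\fR_{G,k}$. The schemes of cocycles are flat and reduced \cite{DHKM1}. So for $k\subseteq\CC$ the elements of $\fR_{G,k}$ are determined by their values on complex semisimple parameters. We fix $e$ and write $R=\fR^e_{G,\Lambda}$.

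By \cite[Theorem 8.2]{DHKM3}, a semisimple correspondence $\sC$ is interpolated by a unique morphism
\[\Phi:\fR_{G,\CC}\to\fZ^{\mathrm{ad}}_{G,\CC}.\]
It is defined over $\QQ(\sqrt q)$, and for quasi-split $G$ it induces isomorphisms $\fR_G\simeq\fZ^{\mathrm{St}}_G\simeq\fE_G$ over $\QQ(\sqrt q)$ and over $\CC$. Since $\fZ_{G,A}\subseteq\fZ_{G,\CC}$, Conjecture \ref{conj}(a) says exactly that $\Phi(\fR_{G,A})\subseteq\fZ_{G,A}$.

\section{A linear form on functions of Langlands parameters}\label{secform}

\subsection{Reductive cosets}
A \emph{reductive coset} is a coset $Y=Cy$ in a complex linear algebraic group, where $C$ is a reductive subgroup which is normalized by $y$ and contains a positive power of $y$. We also require $\fc=\operatorname{Lie}C$ to have a non-degenerate symmetric form invariant under $C$ and $y$. In our examples it is the restriction of an invariant form on the ambient Lie algebra.

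A \emph{representation of $Y$} is an algebraic representation $V$ of $C\rtimes\ZZ$, where $1\in\ZZ$ acts as $y$. It has a trace $\tr_V\in\cO(Y)^C$. By the Peter--Weyl theorem, choosing one extension of each $y$-stable irreducible representation of $C$ gives a basis of $\cO(Y)^C$.

Let $\int_Y$ be the linear form on $\cO(Y)$ which is invariant under translation by $C$ and sends $1$ to $1$. Thus $\int_Y\tr_V=\tr(y\mid V^C)$. For $f\in\cO(Y)^C$ define the power series
\[D_Y(f;t)=\int_Y\frac{f(y)}{\det(1-ty\mid\fc)}.\]
For $f=\tr_V$ this is the graded trace of $y$ on $(V\otimes\cO(\fc))^C$, which is a finite module over $\cO(\fc)^{\langle C,y\rangle}$. Hence $D_Y(f;t)$ is a rational function whose poles are roots of unity.

\subsection{The form $\tau$}
Let $\iota$ be the restriction to inertia of a complex semisimple parameter trivial on $P_F^e$. There are finitely many such $\iota$ up to $\hG$-conjugacy. The images of $\Fr$ under the extensions of $\iota$ form a reductive coset $Y_\iota$ of the centralizer $C_\iota$ of $\iota$ in $\hG$. The connected components of $\operatorname{Spec}R[1/\ell]$ are the images of the connected components of the $Y_\iota$ \cite[\S6.3]{DHKM1}.

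\begin{definition}
For $f\in R[1/\ell]$ put $\tau(f)=\sum_{[\iota]}D_{Y_\iota}(f;q)$.
\end{definition}

\subsection{Hall--Littlewood functions}
Let $Y$ be a reductive coset with $C$ connected, and let $S$ be a maximal torus of $C$. Fix an inner product on $X^*(S)_\QQ$ invariant under the normalizers of $S$ in $C$ and in $Y$. We use it to view characters as rational cocharacters. We say that $f\in\cO(Y)^C$ has \emph{degree at most $d$} if it is a combination of traces of representations whose weights have norm at most $d$.

For $\mu\in X^*(S)$ write $\fc=\mathfrak n^-\oplus\mathfrak m\oplus\mathfrak n$ according to the sign of $(\alpha,\mu)$. Let $P_\mu\supseteq M$ be the subgroups with Lie algebras $\mathfrak n^-\oplus\mathfrak m$ and $\mathfrak m$. Let $\cL_\mu$ be the line bundle on $C/P_\mu$ with fibre $\mu$, so that $H^0(\cL_\mu)$ is irreducible with extreme weight $\mu$.

Suppose that the action of $C$ on $(C/P_\mu,\cL_\mu)$ has been extended to $C\rtimes\ZZ$. Choose $y\in Y$ normalizing $S$ and fixing $\mu$. Then $My$ acts on the fibre at the base point through a function $e_\mu$. Define $h\in\cO(Y)^C$ by
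\begin{equation}\label{defh}
h=\sum_{i,j}(-q)^i(-1)^j\tr_{H^j(C/P_\mu,\;\Omega^i\otimes\cL_\mu)}.
\end{equation}

\begin{lemma}\label{HL}\leavevmode
\begin{enumerate}
\item The function $h-\tr_{H^0(\cL_\mu)}$ has degree less than $|\mu|$.
\item Let $f$ have degree at most $|\mu|$. The coefficient of $\tr_{H^0(\cL_\mu)}$ in $f$ is $\int_{My}fe_\mu^{-1}$, and
\[D_Y(fh;q)=D_{My}(1;q)\int_{My}fe_\mu.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose positive roots for which $\mu$ is dominant, with half sum $\rho$. The bundle $\Omega^i\otimes\cL_\mu$ is filtered by bundles attached to irreducible $M$-modules of highest weights $\mu-\Sigma$, where $\Sigma$ is a sum of $i$ distinct roots of $\mathfrak n$. By Bott's theorem each highest weight $\nu$ in its cohomology satisfies $\nu+\rho=w(\mu+\rho-\Sigma)$ for some $w$ in the Weyl group. Now $w(\rho-\Sigma)=\rho-\Sigma'$ with $\Sigma'$ a sum of positive roots, so $\nu=w\mu-\Sigma'\le\mu$. Equality forces $w\mu=\mu$ and $\Sigma=\rho-w^{-1}\rho$, hence $(\Sigma,\mu)=0$ and $i=0$. Finally, a dominant $\nu<\mu$ has $|\nu|<|\mu|$.

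(2) A weight $\nu$ with $|\nu|\le|\mu|$ satisfies $|(\nu,\mu)|\le(\mu,\mu)$, with equality only if $\nu=\pm\mu$. In an irreducible representation whose weights have norm at most $|\mu|$, such a $\nu$ is extreme and has multiplicity one. This gives the first assertion.

For the second, let $h_t$ be given by \eqref{defh} with $t$ in place of $q$. Let $V$ be a representation of $Y$ and $\mathcal U$ an equivariant bundle with fibre $U$. Then $R\Gamma(C/P_\mu,V\otimes\mathcal U)^C=R\Gamma(P_\mu,V\otimes U)$, which is computed by the Lie algebra complex $(\bigwedge^\bullet(\mathfrak n^-)^*\otimes V\otimes U)^M$. We have $(\mathfrak n^-)^*\simeq\mathfrak n$, and the cotangent fibre is $\mathfrak n^-$. Therefore, as power series,
\[D_Y(fh_t;t)=\int_{My}\frac{fe_\mu}{\det(1-ty\mid\mathfrak m)}\cdot\frac{\det(1-y\mid\mathfrak n)}{\det(1-ty\mid\mathfrak n)}.\]
Grade $\cO(My)$ by translation under the central cocharacter $\mu$ of $M$. Only weight zero contributes to the integral. The second fraction is $1$ plus terms of positive weight. By the previous paragraph, $fe_\mu$ is the constant $\int_{My}fe_\mu$ plus terms of positive weight. So $D_Y(fh_t;t)=D_{My}(1;t)\int_{My}fe_\mu$, and we may put $t=q$ in this identity of rational functions.
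\end{proof}

\subsection{Expansion along nilpotent orbits}
Let $Y$ be any reductive coset. For $\eta:\SL_2\to C$, let $C_\eta$ and $Y_\eta$ be the centralizers of $\eta$ in $C$ and $Y$. If $Y_\eta\neq\emptyset$, let $Y_\eta^c$ be its intersection with a maximal compact subgroup of $\langle C_\eta,Y_\eta\rangle$, with its invariant probability measure $dy$. Write $\fc=\bigoplus_k\fc_k\otimes\Sym^k\CC^2$. The space $\fc_k$ is orthogonal for even $k$ and symplectic for odd $k$. Put $t^\eta=\eta(\operatorname{diag}(t^{1/2},t^{-1/2}))$.

\begin{lemma}\label{nilp}
For $t>1$, with $\eta$ running over $C$-conjugacy classes,
\[D_Y(f;t)=\sum_{[\eta]}\int_{Y_\eta^c}f(yt^\eta)\,\kappa_\eta(y;t)\,dy,\qquad\kappa_\eta(y;t)=\frac{\prod_{k\ge1}\det(1-t^{-k/2}y\mid\fc_k)}{\prod_{k\ge0}\det(1-t^{1+k/2}y\mid\fc_k)}.\]
\end{lemma}

\begin{proof}
We may take $f=\tr_V$ with $V$ a representation of $\langle C,y\rangle$. Let $t\in\mathbb G_m$ act on $\fc$ by $t^{-1}$. The invariants of positive degree in $\cO(\fc)$ cut out the nilpotent cone $\mathcal N$. By the Grothendieck--Serre formula for Hilbert series, the expansion of $D_Y(f;t)$ at infinity is the alternating trace of $(y,t)$ on $(V\otimes H^*_{\mathcal N}(\fc,\cO))^C$.

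Filter this local cohomology by the dimension of the nilpotent orbits. Only the $y$-stable orbits contribute to the trace. By the Jacobson--Morozov theorem they correspond to the classes of $\eta$ with $Y_\eta\ne\emptyset$.

Take such an orbit, through $n=d\eta\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Its normal space is $N=\fc/[n,\fc]$, and the stabilizer of $n$ is $C_\eta\ltimes U_n$ with $U_n$ unipotent. The local cohomology sheaf along the orbit lies in degree $\dim N$, and has an exhaustive filtration by the bundles with fibres $\Sym^jN\otimes\det N$. So the orbit contributes $(-1)^{\dim N}$ times the alternating trace on
\[\big(\textstyle\bigwedge^\bullet\mathfrak u_n^*\otimes V\otimes\Sym N\otimes\det N\big)^{C_\eta}.\]
We compute this trace with the elements $(yt^\eta,t)$, for $y\in Y_\eta$, which fix $n$. They act on $\mathfrak u_n=\bigoplus_{k\ge1}\fc_k$ by $t^{k/2}y$, and on $N=\bigoplus_{k\ge0}\fc_k$ by $t^{-1-k/2}y$. The exponents on $N$ are negative. Hence each power of $t$ receives finitely many contributions, and the series converge uniformly on $Y_\eta^c$ for $t>1$. Summing them, and using that $\fc_k$ is self-dual, gives the formula.
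\end{proof}

\section{The integrality criterion}\label{seccrit}

\subsection{Tame parameters}
Let $H$ be a split connected reductive group over $\Lambda$. Let $W$ act on $H$ through a finite quotient $\Gamma$, preserving a Borel pair with torus $T$. Working in $H\rtimes\Gamma$, put
\[Z_H=\{(y,x)\in H\Fr\times Hs:\ yxy^{-1}=x^q\},\qquad R_H=\cO(Z_H)^H.\]
The scheme $Z_H$ is flat and reduced \cite[\S2]{DHKM1}. For semisimple $x\in H(\CC)s$ let $Y_x=\{y:(y,x)\in Z_H(\CC)\}$. If $Y_x\neq\emptyset$, then $x$ has finite order prime to $p$, and $Y_x$ is a reductive coset of the centralizer $H_x$. There are finitely many classes of such $x$, and $R_H[1/\ell]$ embeds in
\[\mathcal F_H=\prod_{[x]}\cO(Y_x)^{H_x}.\]
For $f\in\mathcal F_H$ put $\tau_H(f)=\sum_{[x]}D_{Y_x}(f;q)$.

\begin{proposition}\label{tame}
If $f\in R_H[1/\ell]$ and $\tau_H(fR_H)\subseteq\Lambda$, then $f\in R_H$.
\end{proposition}

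Say that $H$ is of \emph{permutation type} if $X=X^*(T)$ has a $\Gamma$-stable basis consisting of characters of $H$ and one fundamental weight for each simple root. We assume this until \S\ref{seccentral}. It passes to $\Gamma$-stable standard Levi subgroups.

The group $S=T^s$ is then a torus, whose character group is the group of coinvariants $X_s$. We recall some facts from \cite{St68}. A semisimple $x\in H(\CC)s$ is conjugate into $Ts$, and for $x\in Ts$ the torus $S$ is maximal in $H_x$. The centralizer of $S$ in $H$ is $T$, and $\Omega_H=N_H(S)/T$ is the group of $s$-invariants of the Weyl group. Moreover $H_x$ is connected, since $H_{\mathrm{der}}$ is simply connected and $(H/H_{\mathrm{der}})^s$ is connected.

Fix an inner product on $X_\QQ$ invariant under $\Gamma$ and the Weyl group, and identify $(X_s)_\QQ$ with $X_\QQ^s$. This gives a notion of degree on all the $Y_x$, hence on $\mathcal F_H$.

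\subsection{Residues}
For an $s$-stable standard Levi subgroup $L$ put $Q_L=Ls/\!/L$. Some element of $T(\Lambda)s$ preserves a pinning. So the twisted Chevalley--Steinberg theorem \cite[\S6]{DHKM1} gives
\[Q_L=Q_T/\Omega_L\simeq\operatorname{Spec}\Lambda[X^s]^{\Omega_L}.\]
The $L$-dominant weights in $X^s$ form a monoid $\mathbb N^a\times\ZZ^b$, so $Q_L\simeq\mathbb A^a\times\mathbb G_m^b$.

Suppose $L$ is $\Gamma$-stable. Then $x\mapsto\Fr^{-1}x^q\Fr$ induces an endomorphism $\vartheta$ of $Q_L$. Let $B_L$ be the ring of its fixed point scheme $Q_L^\vartheta$. A point $\xi\in Q_L^\vartheta(\CC)$ has a representative $x\in Ts$, and $Y_\xi^L=Y_x\cap L\Fr$ is then a reductive coset of $L_x$. For $b\in B_L[1/\ell]$ put
\[\res_L(b)=\sum_{\xi\in Q_L^\vartheta(\CC)}b(\xi)\,D_{Y^L_\xi}(1;q).\]

\begin{lemma}\label{residue}
The ring $B_L$ is finite free over $\Lambda$, and $B_L[1/\ell]$ is reduced. The pairing $(b,b')\mapsto\res_L(bb')$ on $B_L$ takes values in $\Lambda$ and is perfect.
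\end{lemma}

\begin{proof}
The preimage of $Q_L^\vartheta$ in $Q_T$ is, as a set, the union over $w\in\Omega_L$ of the loci $\vartheta(\xi)=w\xi$. Each is a fibre of the isogeny $q\Fr^{-1}-w$ of the torus $T_s$. Hence $B_L$ is finite. It is defined by the $a+b$ equations $u_i-\vartheta^*u_i$, where the $u_i$ are coordinates on $Q_L$, so it is a flat complete intersection. By Tate's theorem \cite[Appendix]{MR}, the $B_L$-module $\Hom_\Lambda(B_L,\Lambda)$ is free on a form $r$ such that $\operatorname{Tr}_{B_L/\Lambda}(b)=r(Jb)$, where $J=\det(1-d\vartheta)$.

Let $x$ represent $\xi$, let $M=L_x$, and let $y\in Y_\xi^L$. By Luna's slice theorem, $v\mapsto\exp(v)x$ identifies an analytic neighbourhood of $0$ in $\mathfrak m/\!/M$ with one of $\xi$ in $Q_L$. Under it $\vartheta$ becomes $v\mapsto q\Ad(y)^{-1}v$. Since $\cO(\mathfrak m)^M$ is a graded polynomial ring, it follows that $J(\xi)\ne0$ and $D_{My}(1;q)=J(\xi)^{-1}$. Thus $B_L[1/\ell]$ is reduced and $r=\res_L$.
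\end{proof}

\subsection{Fixed points on flag varieties}
Let $\lambda\in X_s$ be dominant or antidominant. Let $P\supseteq T$ be the parabolic subgroup whose roots satisfy $(\alpha,\lambda)\le0$. Let $L=L_\lambda$ be its standard Levi factor, and put $\cP_\lambda=H/P$. The lattice $X^*(L)$ is spanned by part of our basis. Hence $X^*(L)_s$ injects into $X_s$, and $\lambda$ lifts to some $\chi\in X^*(L)$. Let $\cL$ be the line bundle on $\cP_\lambda$ with fibre $\chi$.

Consider the smooth scheme
\[\mathcal X=\{(x,z)\in Hs\times\cP_\lambda:\ xz=z\}=H\times^PPs.\]
It has a natural map to $Q_L$, and a projective map $\pi$ to $Hs$ whose fibre over $x$ is $\cP_\lambda^x$.

\begin{lemma}\label{fixed}
Let $x\in T(\CC)s$ and $C=H_x$, with Weyl group $W_C$. The connected components of $\cP_\lambda^x$ correspond bijectively to the points of $Q_L$ above the image of $x$ in $Q_H$. As $\lambda$ runs over the dominant elements of $X_s$, these components, with the restrictions of $\cL$, are the pairs $(C/P_\mu,\cL_\mu)$ for $\mu\in X_s/W_C$, each occurring once. The same holds for antidominant $\lambda$.
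\end{lemma}

\begin{proof}
A fixed point $gP$ gives a semisimple element $g^{-1}xg$ of $Ps$. Two fixed points lie in the same $C$-orbit exactly when these elements are $P$-conjugate, that is, when they have the same image in $Q_L$. Every point of $Q_L$ above $x$ arises in this way. There are finitely many such points and $C$ is connected, so the orbits are the components.

The stabilizer in $\Omega_H$ of the image of $x$ in $Q_T$ is $W_C$. So the components are indexed by $W_C\backslash\Omega_H/\Omega_L$, and the one indexed by $w$ is the orbit of $wP$. With its line bundle it is $(C/P_{w\lambda},\cL_{w\lambda})$. It remains to recall that each $\Omega_H$-orbit in $X_s$ has exactly one dominant element $\lambda$, whose stabilizer is $\Omega_L$. The antidominant case is identical.
\end{proof}

\subsection{Integral Hall--Littlewood functions}\label{secint}
Suppose now that $\lambda$ is fixed by $\Fr$. Choose $\nu\in X^*(L)$ with $\Fr\chi-\chi=s^{-1}\nu-\nu$. For $-\lambda$ we use $(-\chi,-\nu)$, and for $\lambda=0$ we use $(0,0)$.

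An element $y\in H\Fr$ gives compatible endomorphisms $\vartheta_y$ of $Hs$ and $\mathcal X$:
\[\vartheta_y(x)=y^{-1}x^qy,\qquad\vartheta_y[g,x']=[y^{-1}g\Fr,\ \Fr^{-1}x'^q\Fr].\]
A local section of $\cL$ on $\mathcal X$ is a function $\sigma$ on an open subset of $H\times Ps$ with $\sigma(ga,a^{-1}x'a)=\chi(a)^{-1}\sigma(g,x')$ for $a\in P$. By the choice of $\nu$, the function $\nu(x's^{-1})\cdot(\sigma\circ\vartheta_y)$ is again a section. This defines an isomorphism $\alpha_y:\vartheta_y^*\cL\to\cL$. If $(y,x)\in Z_L$, then $\vartheta_y$ fixes $[1,x]$, and $\alpha_y$ acts on the fibre there by the unit
\[e_\lambda(y,x)=\chi(\Fr^{-1}y)\,\nu(xs^{-1}).\]
Note that $e_{-\lambda}=e_\lambda^{-1}$.

The map $\mathcal X\to Q_L$ intertwines $\vartheta_y$ and $\vartheta$. So a component of $\cP_\lambda^x$ is stable under $Y_x$ exactly when its point $\xi\in Q_L$ is fixed by $\vartheta$. In that case the $\alpha_y$ extend the action of $H_x$ on its line bundle, and \eqref{defh} gives a function on $Y_x$. Extending by zero, we obtain $h_{\lambda,\xi}\in\mathcal F_H$ for each $\xi\in Q_L^\vartheta(\CC)$. For $b\in B_L[1/\ell]$ put
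\[h_\lambda(b)=\sum_\xi b(\xi)\,h_{\lambda,\xi}.\]

\begin{proposition}\label{integralh}
If $b\in B_L$, then $h_\lambda(b)\in R_H$.
\end{proposition}

\begin{proof}
Lift $b$ to $\cO(Q_L)$ and pull it back to $\mathcal X$. The complex $\mathcal K=R\pi_*\cL$ on $Hs$ is perfect. Base change to $Z_H$, with its universal point $(y,x)$. The map $b\alpha_y$ induces a map $\vartheta_y^*\mathcal K\to\mathcal K$. The section $x$ is fixed by $\vartheta_y$, so derived pullback along it gives an endomorphism of the perfect complex $x^*\mathcal K$ on $Z_H$. Its trace is a regular function on $Z_H$. This function is $H$-invariant because the construction is equivariant.

Traces commute with base change, so we can evaluate the function at a complex point $(y,x)$ with $x$ semisimple. Put $C=H_x$. The fibre $\cP_\lambda^x$ of $\pi$ is smooth. The Koszul complex therefore shows that the homology sheaves of the derived fibre are $\bigwedge^i\mathcal E$, where $\mathcal E$ is dual to the cokernel of $d\pi$. At a point $z$ with parabolic subalgebra $\mathfrak p_z$, this cokernel is
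\[\mathfrak h/(\mathfrak p_z+(1-x)\mathfrak h)=\fc/(\fc\cap\mathfrak p_z)=T_z\cP_\lambda^x.\]
So $\mathcal E=\Omega^1$. For $v\in\fc$ we have $\vartheta_y(\exp(v)x)=\exp(q\Ad(y)^{-1}v)x$. Hence $\vartheta_y^*$ acts on $\bigwedge^i\mathcal E$ as $q^i$ times the natural action of $y$ on $\Omega^i$. The components moved by $y$ contribute nothing to the trace, and a stable component contributes $b(\xi)h_{\lambda,\xi}(y)$. Our function is therefore $h_\lambda(b)$.
\end{proof}

For $f\in\mathcal F_H$ of degree at most $|\lambda|$, define $c_\lambda(f)\in B_L[1/\ell]$ by
\[c_\lambda(f)(\xi)=\int_{Y_\xi^L}fe_\lambda^{-1}.\]

\begin{proposition}\label{basis}
Let $\lambda,\lambda'$ run over the dominant $\Fr$-fixed elements of $X_s$.
\begin{enumerate}
\item Each $f\in\mathcal F_H$ is uniquely a finite sum $\sum_\lambda h_\lambda(b_\lambda)$ with $b_\lambda\in B_{L_\lambda}[1/\ell]$. If $f$ has degree at most $|\lambda|$, then $b_\lambda=c_\lambda(f)$.
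\item We have $\tau_H(h_\lambda(b)h_{-\lambda}(b'))=\res_{L_\lambda}(bb')$, and $\tau_H(h_\lambda(b)h_{-\lambda'}(b'))=0$ for $\lambda\ne\lambda'$.
\end{enumerate}
\end{proposition}

\begin{proof}
For any dominant $\mu$, an element $y\in Y_x$ maps $\cP_\mu^x$ to $\cP_{\Fr\mu}^{x^q}=\cP_{\Fr\mu}^x$, compatibly with the line bundles. By Lemma \ref{fixed}, the pairs consisting of a class $[x]$ and a $Y_x$-stable irreducible representation of $H_x$ thus correspond bijectively to the pairs $(\lambda,\xi)$ with $\xi\in Q_{L_\lambda}^\vartheta(\CC)$. By Lemma \ref{HL}(1), the $h_{\lambda,\xi}$ are unitriangular with respect to the resulting Peter--Weyl basis. With Lemma \ref{HL}(2) this proves (1).

For $\Fr$-fixed $\mu$, dominant or antidominant, and $f$ of degree at most $|\mu|$, Lemma \ref{HL}(2) also gives
\[\tau_H(f\,h_{-\mu}(b))=\res_{L_\mu}(b\,c_\mu(f)).\]
If $|\lambda|\le|\lambda'|$, take $\mu=\lambda'$ and $f=h_\lambda(b)$, and use (1). If $|\lambda'|<|\lambda|$, take $\mu=-\lambda$ and $f=h_{-\lambda'}(b')$, so that $c_\mu(f)=0$.
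\end{proof}

\begin{proof}[Proof of Proposition \ref{tame} for groups of permutation type]
Write $f=\sum h_\lambda(b_\lambda)$. For $b'\in B_{L_\lambda}$, Propositions \ref{integralh} and \ref{basis} give
\[\res_{L_\lambda}(b_\lambda b')=\tau_H(fh_{-\lambda}(b'))\in\Lambda.\]
So $b_\lambda\in B_{L_\lambda}$ by Lemma \ref{residue}, and $f\in R_H$ by Proposition \ref{integralh}.
\end{proof}

\subsection{Central extensions}\label{seccentral}

\begin{proof}[Proof of Proposition \ref{tame} in general]
Choose a surjection onto $X_*(T)$ from a finite free $\ZZ[\Gamma]$-module, and let $T'\to T$ be the corresponding map of tori. Then $\widetilde H=H_{\mathrm{sc}}\rtimes T'$ is of permutation type. It maps equivariantly onto $H$, and the kernel is a central torus $K$.

The relation defining $W$ gives a homomorphism $K\times K\to K$ with kernel $Z_K$. Its image contains $(1-s)K$, and modulo this subgroup it is the isogeny $\Fr-q$ on the second factor. So it is faithfully flat, and $Z_{\widetilde H}\to Z_H$ is a torsor under the diagonalizable group $Z_K$. Thus $R_{\widetilde H}$ is graded by $X^*(Z_K)$, and $R_H$ is its part of weight zero. The form $\tau_{\widetilde H}$ is invariant under $Z_K(\CC)$, so it kills the other weights.

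We claim that $\tau_{\widetilde H}=\operatorname{sgn}(\delta)\tau_H$ on $R_H[1/\ell]$, where $\delta$ is the non-zero integer $\det(1-q\Fr\mid\operatorname{Lie}K^s)$. Fix $x$ and put $C=H_x$. The lifts of $x$, modulo $K$-conjugacy, form a torsor $\mathcal T$ under $K_s$. For each lift $\tilde x$, the connected group $\widetilde H_{\tilde x}$ maps onto $C^\circ$. So $\pi_0(C)$ acts freely on $\mathcal T$, and its orbits are the $\widetilde H$-classes above $[x]$.

A component $C^\circ y$ of $Y_x$ defines a map $\tilde x\mapsto\tilde y^{-1}\tilde x^q\tilde y$ of $\mathcal T$, where $\tilde y$ lifts $y$. This map is affine with linear part $q\Fr^{-1}$, so it has $|\delta|$ fixed points. They are the $\tilde x$ for which $Y_{\tilde x}$ maps onto $C^\circ y$. For each of them, and $g\in R_H[1/\ell]$, we have $D_{Y_{\tilde x}}(g;q)=\delta^{-1}D_{C^\circ y}(g;q)$. Summing over the components and dividing by $|\pi_0(C)|$ gives $\operatorname{sgn}(\delta)D_{Y_x}(g;q)$, as claimed.

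Now let $g\in R_{\widetilde H}$, with weight zero part $g_0$. Then $\tau_{\widetilde H}(fg)=\pm\tau_H(fg_0)\in\Lambda$. Hence $f\in R_{\widetilde H}$. As $f$ has weight zero, it lies in $R_H$.
\end{proof}

\subsection{Wild ramification}\label{secwild}
We recall the reduction to tame parameters from \cite[\S\S3--4]{DHKM1}. Over $\Lambda$ there is a finite decomposition
\[Z^1(W_F^0/P_F^e,\hG)=\coprod_\beta\hG\times^{C(\beta)}Z^1_\beta.\]
Here $\beta$ is a cocycle on $P_F$ with centralizer $C(\beta)$, and $Z^1_\beta$ is the scheme of its extensions. The group $H=C(\beta)^\circ$ is split reductive, and $\Delta=\pi_0(C(\beta))$ is constant. Moreover $Z^1_\beta$ is, $H$-equivariantly, a finite disjoint union of schemes $Z_{H,i}$ of tame parameters, for finite actions of $W$ on $H$ preserving a Borel pair. Hence
\[R=\prod_\beta R^\beta,\qquad R^\beta=\Big(\prod_iR_{H,i}\Big)^\Delta.\]

\begin{proof}[Proof of Theorem \ref{criterion}]
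We may assume $f\in R^\beta[1/\ell]$. The form $\tau'=\sum_i\tau_{H,i}$ is $\Delta$-invariant. Let $\iota$ extend $\beta$, and put $m=[C_\iota:C_\iota\cap H]$. The $C(\beta)$-class of $\iota$ splits into $|\Delta|/m$ classes under $H$, and $Y_\iota$ splits into $m$ cosets of $C_\iota\cap H$. Hence $\tau'=|\Delta|\tau$ on $R^\beta[1/\ell]$. For $g\in\prod_iR_{H,i}$ it follows that
\[\tau'(fg)=\tau\Big(f\sum_{\delta\in\Delta}\delta g\Big)\in\Lambda.\]
By Proposition \ref{tame}, $f\in\prod_iR_{H,i}$. Being $\Delta$-invariant, $f$ lies in $R^\beta$.
\end{proof}

\section{Gelfand--Graev representations and the Plancherel measure}

In this section $G$ is quasi-split, $(U,\psi)$ is a Whittaker datum, and $\sC$ is a semisimple correspondence.

\subsection{The formula of Hiraga, Ichino and Ikeda}
Fix an additive character of $F$ of level zero, and give $G$ the associated Haar measure of \cite{HII}; see \cite[\S1.1]{BP25}. Open pro-$p$ subgroups have volume in $p^\QQ\subset\Lambda^\times$. Harish-Chandra's Plancherel formula \cite{Wal} reads
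\begin{equation}\label{planch}
\phi(1)=\sum_M\frac1{|W(M)|}\int_{\Pi_2(M)}\tr(i_M^G\omega)(\phi)\,\mu(\omega)\,d\omega\qquad(\phi\in C_c^\infty(G)).
\end{equation}
Here $M$ runs over standard Levi subgroups up to conjugacy, $W(M)=N_G(M)/M$, and $\Pi_2(M)$ is the set of discrete series. The maximal compact subgroup of $Z(\widehat M)^{W_F,\circ}$ acts on $\Pi_2(M)$ by unramified twists, and $d\omega$ is locally its probability Haar measure.

For an $\SL_2$-parameter $\varphi$, let $S_\varphi$ be its centralizer in $\hG$. Let $\gamma^*(\varphi)$ be the value at $z=0$ of $(1-q^{-z})^{-r}\gamma(z,\Ad\circ\varphi)$, where $r$ is the order of vanishing of the gamma factor and $\Ad$ is taken on $\operatorname{Lie}\hG$.

\begin{definition}\label{defP}
We say that $\sC$ \emph{satisfies the Hiraga--Ichino--Ikeda formula for generic representations} if for each $M$ there is a bijection $\omega\mapsto\varphi_\omega$, from the $\psi_M$-generic discrete series of $M$ to the classes of bounded discrete parameters of $M$, such that:
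\begin{enumerate}
\item it commutes with unramified twists;
\item the $\sC$-parameter of the constituents of $i_M^G\omega$ is the semisimplification $\varphi_\omega^{\mathrm{ss}}$;
\item $\mu(\omega)=|\gamma^*(\varphi_\omega)|/|\pi_0(S_{\varphi_\omega})|$ for almost all $\omega$.
\end{enumerate}
\end{definition}

Assume this. For a semisimple parameter $\varphi$ with inertial restriction $\iota$, put
\[u(\varphi)=\det(-\varphi(\Fr)\mid\fc_\iota)\;q^{\dim\fc_\iota+a(\iota)/2},\]
where $a(\iota)$ is the Artin conductor of $\Ad\circ\iota$. This function is locally constant, so $u\in R[1/\ell]$. It takes finitely many values, all in $\pm q^{\ZZ/2}$.

\begin{proposition}\label{spectral}
For $f\in R[1/\ell]$, extended by zero to all parameters,
\[\tau(uf)=\sum_M\frac1{|W(M)|}\int_{\omega\text{ generic}}f(\varphi_\omega^{\mathrm{ss}})\,\mu(\omega)\,d\omega.\]
\end{proposition}

\begin{proof}
We compare two measures on the space of classes of bounded parameters of $G$.

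This space is the disjoint union over $M$ of the spaces of bounded discrete parameters of $M$ modulo $W(M)$. At a general point $\varphi$ the group $W(M)$ acts freely and $S_\varphi^\circ=Z(\widehat M)^{W_F,\circ}$. Twisting by the maximal compact subgroup of this torus, with its probability measure $d\zeta$, is a chart near $\varphi$. So the right side is the integral of $f(\varphi^{\mathrm{ss}})$ against $|\gamma^*(\varphi)|\,|\pi_0(S_\varphi)|^{-1}d\zeta$.

A bounded parameter is also given by a triple $(\iota,\eta,y)$ with $\eta:\SL_2\to C_\iota$ and $y\in(Y_\iota)^c_\eta$, and then $\varphi^{\mathrm{ss}}(\Fr)=yq^\eta$. By Lemma \ref{nilp}, the left side is the integral of $f(\varphi^{\mathrm{ss}})$ against $u\,\kappa_\eta(y;q)\,dy$. Put $\mathfrak s=\operatorname{Lie}S_\varphi$. By Weyl's integration formula for a coset of a compact group, the image of $dy$ near a general class is
\[|\det(1-y\mid\fc_0/\mathfrak s)|\,|\pi_0(S_\varphi)|^{-1}d\zeta.\]
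So it suffices to show that
\begin{equation}\label{gam}
|\gamma^*(\varphi)|=u\,\kappa_\eta(y;q)\,|\det(1-y\mid\fc_0/\mathfrak s)|.
\end{equation}

The gamma factor depends only on $\varphi^{\mathrm{ss}}$. For real $z$ its absolute value is
\[q^{a(\iota)(1/2-z)}\left|\frac{\det(1-q^{-z}yq^\eta\mid\fc)}{\det(1-q^{z-1}yq^\eta\mid\fc)}\right|.\]
The quotient telescopes on each $\fc_k\otimes\Sym^k\CC^2$ as $z\to0$, and we obtain
\[|\gamma^*(\varphi)|=q^{a(\iota)/2}\,|\det(1-y\mid\fc_0/\mathfrak s)|\left|\frac{\prod_{k\ge1}\det(1-q^{k/2}y\mid\fc_k)}{\prod_{k\ge0}\det(1-q^{-1-k/2}y\mid\fc_k)}\right|.\]
The action of $y$ on $\fc_k$ is unitary and self-dual. So for $t>1$ we have $\det(1-t^{-1}y\mid\fc_k)>0$ and
\[\det(1-ty\mid\fc_k)=\det(-y\mid\fc_k)\,t^{\dim\fc_k}\det(1-t^{-1}y\mid\fc_k).\]
As $\sum_k(k+1)\dim\fc_k=\dim\fc$, this proves \eqref{gam} up to sign. The sign of $\kappa_\eta(y;q)$ is $\prod_k\det(-y\mid\fc_k)$. Since $\fc_k$ is symplectic for odd $k$, this equals $\det(-yq^\eta\mid\fc)$, which is the sign of $u$.
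\end{proof}

\subsection{The endomorphism ring}

\begin{theorem}\label{localiso}
Suppose that $\sC$ is as in Definition \ref{defP}, and that $\Phi(\fR_{G,\Lambda})\subseteq\fZ_{G,\Lambda}$. Then $\fR_{G,\Lambda}\to\fE_{G,\Lambda}$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $\cW$ be the summand of the $\Lambda[G]$-module $\operatorname{ind}_U^G\psi$ cut out by the idempotent of $R$, and let $E=\operatorname{End}_{\Lambda[G]}(\cW)$. By \cite[Theorem 5.17]{DHKM3} it suffices to show that $R=E$ for each $e$.

As $\fR_{G,\CC}\simeq\fE_{G,\CC}$, the module $\cW[1/\ell]$ has finitely many Bernstein components. So $\cW$ has bounded depth, and it is finitely generated and projective by \cite[Corollary 5.12]{DHKM3}. It follows that
\[R\subseteq E\subseteq E[1/\ell]=R[1/\ell].\]

Write $\cW$ as a summand of $\Lambda[G/J]^m$, with $J$ an open pro-$p$ subgroup. An element $f\in E$, extended by zero, is a matrix $(f_{ij})$ of $\Lambda$-valued functions in the Hecke algebra of $J$. Put $\phi=\sum_if_{ii}$. For an admissible complex representation $\pi$, the trace of $\pi(\phi)$ is the trace of $f$ on $\Hom_G(\cW,\pi)$.

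For $\omega\in\Pi_2(M)$, Frobenius reciprocity and \cite[Proposition 5.9]{DHKM3} give
\[\Hom_G(\operatorname{ind}_U^G\psi,i_M^G\omega)\simeq\Hom_{U\cap M}(\omega^\vee,\psi_M^{-1}).\]
As $\omega$ is unitary, this space has dimension one if $\omega$ is $\psi_M$-generic, and is zero otherwise. The element $f$ acts on it by $f(\varphi^{\mathrm{ss}}_\omega)$. So \eqref{planch} and Proposition \ref{spectral} show that
\[\tau(uf)=\phi(1)\in\Lambda\qquad\text{for all }f\in E.\]

Since $E$ is a ring containing $R$, we get $\tau(ufR)\subseteq\Lambda$ for all $f\in E$. By Theorem \ref{criterion}, $uE\subseteq R$, and in particular $u\in R$. The element $u$ satisfies a monic polynomial over $\Lambda$ whose constant term is a unit, so $u^{-1}\in R$. Hence $E=R$.
\end{proof}

\section{The integral centre}

\subsection{Descent of coefficients}
Let $2\rho$ be the sum of the positive roots of $G$, viewed as a cocharacter of $\hG$. Its restriction to $\mu_2$ is central and $W_F$-invariant. So $\mu_2$ acts on parameters by multiplying the image of $\Fr$. Consider the following conditions on a semisimple correspondence.
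\begin{enumerate}
\item[(I)] For every $\Lambda$, we have $\Phi(\fR_{G,\Lambda})\subseteq\fZ_{G,\Lambda}$.
\item[(T)] For $\sigma\in\operatorname{Aut}(\CC)$ and irreducible $\pi$, the parameter $\sC(\pi^\sigma)$ is the translate of $\sC(\pi)^\sigma$ by $\sigma(\sqrt q)/\sqrt q\in\mu_2$.
\end{enumerate}
We need (T) because $A$ may fail to be normal at $2$.

\begin{lemma}\label{descent}
Conditions (I) and (T) imply Conjecture \ref{conj}(a).
\end{lemma}

\begin{proof}
The action of $\mu_2$ gives a grading $\fR^e_{G,\ZZ[1/p]}=R^+\oplus R^-$. Let $f\in R^+\oplus\sqrt qR^-$. By \cite[Proposition 3.4]{DHKM3}, the depth $n$ component of $\Phi(f)$ lies in $\fZ_{G,\ZZ[1/p],n}\otimes\CC$. By (T) it is fixed by $\operatorname{Aut}(\CC)$, hence rational. By (I) it is integral at every $\ell\neq p$. So it lies in $\fZ_{G,\ZZ[1/p],n}$. These elements $f$ span $\fR^e_{G,A}$ over $A$, and each depth component of $\Phi$ factors through some $\fR^e_{G,\CC}$.
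\end{proof}

The next lemma will give (I).

\begin{lemma}\label{lattice}
Let $\mathcal S$ be a torsion-free smooth $\Lambda[G]$-module which surjects onto $C_c^\infty(G,\Lambda)$. If $z\in\fZ_{G,\CC}$ preserves $\mathcal S\subseteq\mathcal S[1/\ell]$, then $z\in\fZ_{G,\Lambda}$.
\end{lemma}

\begin{proof}
The element $z$ preserves $C_c^\infty(G,\Lambda)$, and $\fZ_{G,\Lambda}$ is the ring of bimodule endomorphisms of this Hecke algebra.
\end{proof}

\subsection{The Fargues--Scholze correspondence}

\begin{proposition}\label{FSint}
If $\sC$ is the Fargues--Scholze correspondence, it satisfies (I) and (T).
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{Sch}, the correspondence depends on $\ell$ and on the isomorphism $\overline\QQ_\ell\simeq\CC$ only through the image of the chosen square root of $q$. That square root serves to remove the cyclotomic twist from the Satake group \cite[\S VI.11]{FS}, by means of $(2\rho)(\sqrt q)$. Changing its sign therefore translates parameters by $-1\in\mu_2$. This gives (T).

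For (I), embed $G$ in a group $G'$ with the same derived group and connected centre. Then $\pi_1(\hG')$ is torsion-free, so \cite[Chapter IX]{FS} provides a map $\fR_{G',\Lambda}\to\fZ_{G',\Lambda}$ for every $\ell\ne p$. Given $f\in\fR_{G,\Lambda}$, pull it back along $\hG'\to\hG$, and let $z'\in\fZ_{G',\Lambda}$ be the image.

By \cite[Theorem I.9.6]{FS}, $\Phi(f)$ and $z'$ act by the same scalar on each irreducible complex representation of $G'$. The $G'$-maps to such representations separate the elements of $C_c^\infty(G',\CC)$. So $\Phi(f)=z'$ on this space, and Lemma \ref{lattice} applies to $\mathcal S=C_c^\infty(G',\Lambda)$.
\end{proof}

By \cite[\S1.3]{DvHKZ}, for unitary and odd special orthogonal groups over any $p$-adic field, the Fargues--Scholze correspondence is the semisimplification of the classical one. For even special orthogonal groups the same holds up to conjugacy by the full complex orthogonal group. There we \emph{take} $\sC$ to be the Fargues--Scholze correspondence, as in the refinement given in \emph{loc.\ cit.} Its axioms are checked in \S\ref{seceven}.

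\subsection{Symplectic groups}

\begin{proposition}\label{Spint}
The semisimple local Langlands correspondence for $G=\Sp_{2n}$ satisfies (I) and (T).
\end{proposition}

\begin{proof}
Let $G'$ be the split group $\SO_{4n}$. The inclusions $\SO_{2n+1}\times\mathbb G_m^{n-1}\subset\SO_{2n+2}\times\mathbb G_m^{n-1}\subset\SO_{4n}$ give a morphism $j$ over $\ZZ[1/p]$ from parameters of $G$ to parameters of $G'$. On complex points,
\[j(\varphi)=\varphi\oplus\bigoplus_{|i|<n}|\cdot|^i.\]
As $j(\varphi)$ has a trivial orthogonal summand, its $\mathrm O_{4n}(\CC)$-class is a single $\SO_{4n}(\CC)$-class.

The Weil representation of the dual pair $(\Sp_{2n},\mathrm O_{4n})$ can be realized on $C_c^\infty(\mathrm M_{2n}(F),\CC)$, with $G$ acting by left translation. The orthogonal group acts through right translations scaled by $|\det|^n$, multiplication by additive characters, and partial Fourier transforms. So both groups preserve $\mathcal S=C_c^\infty(\mathrm M_{2n}(F),\Lambda)$. Restriction to the closed subset $G$ maps $\mathcal S$ onto $C_c^\infty(G,\Lambda)$.

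We use the following known description of the theta correspondence: if $\pi\otimes\pi'$ is an irreducible quotient of $\mathcal S[1/\ell]$ under $G\times G'$, then
\begin{equation}\label{theta}
\sC_{G'}(\pi')=j(\sC_G(\pi)).
\end{equation}
For Arthur's parameters, Kudla's theorem on supercuspidal supports \cite{Kud} reduces this to pairs of supercuspidal representations of smaller groups, whose parameters are given in \cite[\S4]{AG}. By \cite{DvHKZ} and the remark on classes above, \eqref{theta} holds with $\sC_{G'}$ the Fargues--Scholze correspondence.

Let $f\in\fR^e_{G,\Lambda}$. By Proposition \ref{surj}, $f=j^*f'$ for some $f'\in\fR^e_{G',\Lambda}$. By Proposition \ref{FSint}, $\Phi_{G'}(f')$ preserves $\mathcal S$. By \eqref{theta}, it agrees with $\Phi_G(f)$ on every irreducible quotient of $\mathcal S[1/\ell]$. These quotients separate the elements of $\mathcal S[1/\ell]$, by the direct integral decomposition of the unitary representation $L^2(\mathrm M_{2n}(F))$; see \cite{Ber}. So $\Phi_G(f)$ preserves $\mathcal S$, and Lemma \ref{lattice} gives (I).

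Every irreducible $\pi$ occurs in \eqref{theta}, since the pair is in the stable range. An automorphism of $\CC$ carries the Weil representation to the one for another additive character, and \eqref{theta} holds for all additive characters. The action of $\mu_2$ is trivial for both $G$ and $G'$. So (T) for $G$ follows from (T) for $G'$.
\end{proof}

\section{Local Langlands in families}

\subsection{General reductive groups}

\begin{proof}[Proof of Theorem \ref{general}]
Part (1) follows from Proposition \ref{FSint} and Lemma \ref{descent}.

For (2), the map from $\fR^e_{G,A}$ to the corresponding factor of $\fE_{G,A}$ is injective by Section \ref{secnot}. Let $N$ be its cokernel. By Theorem \ref{localiso}, $N\otimes_A\Lambda=0$ for every $\Lambda$. Hence $N\otimes_AA'=0$, where $A'$ is the normalization of $A$. Since $2A'\subseteq A$, multiplication by $2$ on $N$ factors through $N\otimes_AA'$, so $2N=0$. Also $N\otimes_Ak=0$ for every residue field $k$ of $A$. As $A/2A$ is Artinian or zero, $N=0$. Thus $\fR_{G,A}\simeq\fE_{G,A}$.

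Finally, an element of $\fZ^{\mathrm{St}}_{G,A}$ equals $\Phi(f)$ for some $f\in\fR_{G,\QQ(\sqrt q)}$. It therefore lies in $\fZ^{\mathrm{ad}}_{G,A}$ and maps into $\fE_{G,A}$. So $f\in\fR_{G,A}$.
\end{proof}

\subsection{Even special orthogonal groups}\label{seceven}
For these groups we check the axioms $(\sC1)$--$(\sC8)$ of \cite[Definition 6.19]{DHKM3}, and construct the bijections of Definition \ref{defP}. The compatibilities with twists, central characters, parabolic induction and automorphisms hold by \cite[Theorem I.9.6]{FS} and \cite{Sch}. The comparison in \cite{DvHKZ} shows that the fibres are finite and that supercuspidal representations come from discrete parameters.

Let $G$ be quasi-split, and let $\theta$ be the pinned outer automorphism fixing $\psi$. Take an $\mathrm O_{2n}(\CC)$-class of discrete parameters. By \cite[Theorem 2.2.4, Proposition 8.3.2]{Art} and \cite{Ato}, the $\psi$-generic representations attached to it form one $\theta$-orbit, whose size is the number of $\hG$-classes in the given class. If this number is two, every irreducible summand has even dimension. The semisimplification then has no self-dual irreducible summand of odd dimension, so the two $\hG$-classes have distinct semisimplifications. As $\sC$ commutes with $\theta$, it matches them with the two generic representations. This gives the bijection for $G$. Levi subgroups are products of such groups with general linear groups, so we obtain it for them too.

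By M\oe glin's criterion \cite[Theorem 3.3]{Xu}, a generic discrete series is supercuspidal exactly when its parameter is trivial on $\SL_2$. Each semisimple parameter is an unramified twist of a discrete parameter of a Levi subgroup, in a way which is unique up to conjugacy. The conjugations between standard Levi subgroups can be chosen to respect the pinnings, hence the characters $\psi_M$. So each semisimple parameter comes from exactly one generic supercuspidal support. This is $(\sC5)$, and it includes surjectivity.

\subsection{Classical groups}

\begin{proof}[Proof of Theorem \ref{main}]
In each case we have a semisimple correspondence, by \cite[Corollary 7.16]{DHKM3} or \S\ref{seceven}. It satisfies (I) and (T). For unitary and special orthogonal groups this follows from \cite{DvHKZ} and Proposition \ref{FSint}, and for symplectic groups it is Proposition \ref{Spint}. So Conjecture \ref{conj}(a) holds by Lemma \ref{descent}.

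Let $G$ be quasi-split. We check Definition \ref{defP}. For even orthogonal groups the bijections were constructed in \S\ref{seceven}. For the other groups they exist because each tempered packet has exactly one $\psi$-generic member; see the proof of \cite[Proposition 7.15]{DHKM3}. Conditions (1) and (2) are the compatibilities with twisting and with parabolic induction \cite[Proposition 7.9]{DHKM3}.

Condition (3) is due to Beuzart-Plessis for unitary groups \cite{BP21}, and for symplectic and even special orthogonal groups \cite[Theorem 1.1]{BP25}. For odd special orthogonal groups it follows, as explained in \cite[\S1.3]{BP25}, from two known results. One is the formal degree formula, proved in \cite{ILM} for these groups and in \cite{HII} for general linear groups. The other is Langlands' formula for the composite of standard intertwining operators \cite[Proposition 2.3.1]{Art}.

Theorem \ref{general}(2) now completes the proof.
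\end{proof}

\appendix
\section{Functions on odd orthogonal parameters}\label{app}

\subsection{Tame parameters}
Let $q$ be odd, and let $W$ act trivially on $H=\SO_{2k+1}$ and $\widetilde H=\mathrm{GSpin}_{2k+1}$. The group $\widetilde H$ is of permutation type. We use \S\ref{secint} for it, with $\chi=\lambda$ and $\nu=0$, so that $e_\lambda=\lambda(y)$. As in \S\ref{seccentral}, $R_H$ is the ring of invariants in $R_{\widetilde H}$ of the group $\mathbb G_m\times\mu_{q-1}$, which scales $(y,x)$.

Let $\mathrm{sim}$ be the similitude character, and put $\epsilon=\mathrm{sim}(x)^{(q-1)/2}\in R_H$. If $\tilde y,\tilde x$ are lifts of a point of $Z_H$ to the spin group, then $\epsilon=\tilde y\tilde x\tilde y^{-1}\tilde x^{-q}\in\mu_2$.

\begin{lemma}\label{leading}
If $\lambda$ is dominant and $f\in R_{\widetilde H}$ has degree at most $|\lambda|$, then $c_\lambda(f)\in B_{L_\lambda}$.
\end{lemma}

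\begin{proof}
Put $L=L_\lambda$, and grade $\cO(Z_L)$ by translating $y$ by an integral multiple of the central cocharacter $\lambda$. As in the proof of Lemma \ref{HL}, the weight zero part of $fe_\lambda^{-1}$ is the pullback of $c_\lambda(f)$ along $Z_L\to Q_L^\vartheta$. So this pullback is integral. It is therefore enough to find an open subscheme of $Z_L$ which is faithfully flat over $Q_L^\vartheta$. Following Shotton \cite{Sho}, we take the locus where $x$ is regular.

Since $L_{\mathrm{der}}$ is simply connected, $L^{\mathrm{reg}}\to Q_L$ is smooth and surjective, and its geometric fibres are single conjugacy classes \cite{St65}. Consider
\[L\times L^{\mathrm{reg}}\to L^{\mathrm{reg}}\times_{Q_L}L^{\mathrm{reg}},\qquad(y,x)\mapsto(yxy^{-1},x).\]
This is a surjection of smooth $\Lambda$-schemes whose fibres have the expected dimension, namely the rank of $L$. So it is faithfully flat.

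If $x$ is regular and lies above $Q_L^\vartheta$, then $x^q$ is regular: the semisimple parts of $x$ and $x^q$ have the same centralizer, and $q$ is invertible. Pulling back along $x\mapsto(x^q,x)$, we see that the regular locus of $Z_L$ is faithfully flat over $L^{\mathrm{reg}}\times_{Q_L}Q_L^\vartheta$, hence over $Q_L^\vartheta$.
\end{proof}

\begin{lemma}\label{generators}
The $\Lambda$-algebra $R_H$ is generated by $\epsilon$ and the coefficients of the characteristic polynomials of elements of $\Lambda[W]$ on the standard representation.
\end{lemma}

\begin{proof}
Let $R_0$ be the subalgebra that they generate. We argue by induction on the degree $d$ of $f\in R_H$. Let $\lambda$ be dominant with $|\lambda|=d$, and put $L=L_\lambda$. It suffices to find $g\in R_0$ of degree at most $d$ with $c_\lambda(g)=c_\lambda(f)$, and with $c_{\lambda'}(g)=0$ for the other dominant $\lambda'$ of norm $d$.

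The function $f$ is invariant under $\mathbb G_m\times\mu_{q-1}$. So $c_\lambda(f)=0$ unless $\lambda$ is a weight of $H$, and by Lemma \ref{leading} we have $c_\lambda(f)\in B_L^{\mu_{q-1}}$. This ring is spanned by the images of class functions on $L$ whose central weight is divisible by $q-1$. As $\mathrm{sim}$ has weight two, it is spanned by the elements $\epsilon^ib$ with $b\in\Lambda[t_1^{\pm1},\dots,t_k^{\pm1}]^{\Omega_L}$, where the $t_a$ are the usual coordinates on the torus of $H$. So it is enough to realize each such $b$.

Write $\lambda=\sum_j\varpi_{i_j}$, where $\varpi_i=(1^i,0^{k-i})$. Let $g_0$ be a Weyl-invariant Laurent polynomial, viewed as a class function, and let $g_j\in\Lambda[t^{\pm1}]$. Put
\[g=g_0(x)\prod_j\tr\big(\textstyle\bigwedge^{i_j}(y\,g_j(x))\big)\in R_0.\]
On each $Y_x$ this is a matrix coefficient of $\bigotimes_j\bigwedge^{i_j}\CC^{2k+1}$. The weights of that representation have norm at most $d$. Those of norm $d$ are the Weyl conjugates of $\lambda$, and they have multiplicity one. Hence $g$ has degree at most $d$, the other $c_{\lambda'}(g)$ vanish, and
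\[c_\lambda(g)=g_0\prod_j\prod_{a\le i_j}g_j(t_a).\]
The residue field of $\Lambda$ is infinite, so the products $\prod_{a\le i}g_j(t_a)$ span the symmetric Laurent polynomials in $t_1,\dots,t_i$. The span of the $c_\lambda(g)$ is therefore the ring generated by these, for $i=i_j$, and by the Weyl invariants. Dividing monic polynomials, we find in this ring the coefficients of the characteristic polynomial of each block of $L$, and the inverse of its determinant. These generate the $\Omega_L$-invariants.
\end{proof}

\subsection{Restriction from the even orthogonal group}

\begin{proposition}\label{surj}
Let $G=\Sp_{2n}$, and let $G'$ and $j$ be as in the proof of Proposition \ref{Spint}. Then $j^*:\fR^e_{G',\Lambda}\to\fR^e_{G,\Lambda}$ is surjective.
\end{proposition}

\begin{proof}
For $a\in\Lambda[W_F^0]$, the characteristic polynomial of $j(\varphi)(a)$ is that of $\varphi(a)$ times a fixed monic polynomial over $\Lambda$. So the image of $j^*$ contains the coefficients of the characteristic polynomial of $\varphi(a)$.

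\emph{Suppose $\ell\ne2$.} Let $R_0\subseteq R_1=\fR^e_{G,\ZZ_\ell}$ be the subalgebra generated by these coefficients, for $a\in W_F^0$. Since $\ell\nmid|\pi_1(\hG)|$, the ring $R_1$ is generated by the images of the rings $\cO(\hG^r)^{\hG}$ under evaluation at tuples in $W_F^0$ \cite[Theorem VIII.3.6]{FS}. Over a field of characteristic other than two, $\cO(\hG^r)^{\hG}$ is generated by coefficients of characteristic polynomials of words, by Zubkov's theorem \cite{Zub}; see \cite[\S4]{Qua}. Applying this over $\QQ_\ell$ and $\mathbb F_\ell$, we see that $R_1/R_0$ is $\ell$-power torsion and $\ell$-divisible. It is also a finite $R_0$-module, because $R_1$ is finite over the ring of class functions of $\varphi(\Fr)$ \cite[\S2]{DHKM2}. So it is zero.

\emph{Suppose $\ell=2$}, so that $p$ is odd. Fix $\beta$ as in \S\ref{secwild}. Distinct $\beta$ remain non-conjugate in $\hG'$, so we may work with the factor $R^\beta$. Decompose the standard quadratic module as $V_0\perp V_1$, where $V_0$ is the module of $P_F$-invariants. A group of odd order has no non-trivial self-dual irreducible representation. Hence $V_1$ has even rank, and the centralizer $H_1$ of $P_F$ in $\mathrm O(V_1)$ is a product of general linear groups.

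Let $Z_1$ be the scheme of orthogonal actions $\varphi_1$ of $W_F^0$ on $V_1$ extending $\beta$. The quadratic character $\det\varphi_1$ is locally constant on $Z_1$. Every extension of $\beta$ is uniquely of the form $(\det\varphi_1\cdot\varphi_0)\perp\varphi_1$, with $\varphi_0$ a tame parameter for $H=\SO(V_0)$. Therefore
\[R^\beta=R_H\otimes_\Lambda\cO(Z_1)^{H_1}.\]
A parameter for $G'$ extending $\beta$ also preserves $V_1$, so the second factor lies in the image of $j^*$. So do the coefficients of the characteristic polynomials of $\varphi_0$: apply the first paragraph to multiples of the idempotent of $P_F$-invariants, and untwist by $\det\varphi_1$. By Lemma \ref{generators}, only $\epsilon(\varphi_0)$ remains.

Lift $\Fr$ and $s$ to $W_F^0$, and put $v=\Fr\,s\,\Fr^{-1}s^{-q}\in P_F$. Given a parameter for $G'$ extending $\beta$, lift the images of $\Fr$ and $s$, fppf locally, to $\tilde y,\tilde x\in\mathrm{Spin}_{4n}$. Since $q$ is odd, $\tilde y\tilde x\tilde y^{-1}\tilde x^{-q}$ does not depend on the lifts. It differs from a fixed lift of $\beta(v)$ by an element $w\in\mu_2$. The centralizer of $\beta$ in $\hG'$ is connected, so $w$ is invariant under it and defines an element of $\fR^e_{G',\Lambda}$.

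Now $j(\varphi_0,\varphi_1)$ is the product of $\varphi_0$ with $j(1,\varphi_1)$, and the latter centralizes the connected group $H$. Their lifts to $\mathrm{Spin}_{4n}$ therefore commute, and
\[w(j(\varphi_0,\varphi_1))=\epsilon(\varphi_0)\,w(j(1,\varphi_1)).\]
The last factor is a unit of $\cO(Z_1)^{H_1}$. Hence $\epsilon$ lies in the image of $j^*$.
\end{proof}

\end{document}
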